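\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\def\H{\mathcal H}
\def\R{\mathbb R}
\def\e{\varepsilon}
\def\g{\gamma}
\def\de{\delta}
\def\pa{\partial}
\newcommand{\dist}{\mathop{\mathrm{dist}}}
\newcommand{\ov}{\overline}
\newcommand{\iso}{\delta_{\rm iso}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Linear stability of Euclidean concentration]{Linear stability of the \\ Euclidean concentration inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Figalli, Maggi and Mooney proved that the deficit $\de$ in the Euclidean concentration inequality bounds the square of the $L^1$-distance of a set from the balls. We show that it bounds the \emph{first power} of the distance from the convex sets, with a constant that depends neither on the radius of the neighborhood nor on the dimension. More precisely, for every $\eta\in(0,1)$ the set lies within relative distance $C\de/\eta$ of a convex body whose principal radii of curvature all differ from the radius of the ball by a factor between $1-\eta$ and $1+\eta$. Both exponents are optimal, and $\eta=\sqrt\de$ gives back the quadratic estimate. The same statement holds for the isoperimetric deficit.
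\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Among sets of given volume, balls have the smallest $r$-neighborhoods. Figalli, Maggi and Mooney \cite{FMM} proved the sharp quantitative form of this fact: a set with deficit $\de$ is at distance at most $C(n)\sqrt\de$ from a ball, uniformly in $r$. Their theorem contains the sharp quantitative isoperimetric inequality \cite{FMP08} as the limit $r\to0^+$.

The square root cannot be avoided, because of ellipsoids. Ellipsoids, however, are smooth and convex, and one may ask if every set at distance of order $\sqrt\de$ from the balls is essentially of this kind. We prove that this is so. After a modification of volume $C\de$, any set becomes a convex body with curvatures close to those of a ball. Thus holes, dents, spikes and oscillations of large curvature are all paid for linearly, and at a rate which is the same for every $r$ and in every dimension.

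\subsection{Statement of the main theorem}
Let $n\ge2$, and let $E\subset\R^n$ be measurable with $0<|E|<\infty$. We write $r_E=(|E|/|B_1|)^{1/n}$ and $I_r(E)=\{x:\dist(x,E)<r\}$. The concentration inequality says that
\begin{equation}\label{conc}
r_{I_r(E)}\ge r_E+r\qquad\forall\,r>0\,.
\end{equation}
As in \cite{FMM}, the deficit and the Fraenkel asymmetry are
\[
\de_r(E):=\max\Big\{\frac r{r_E},\frac{r_E}r\Big\}\Big(\frac{|I_r(E)|}{|B_{r_E+r}|}-1\Big),\qquad
\alpha(E):=\inf_{x\in\R^n}\frac{|E\Delta B_{r_E}(x)|}{|E|}\,,
\]
and the main theorem of that paper is
\begin{equation}\label{fmm}
\alpha(E)^2\le C(n)\,\de_r(E)\qquad\forall\,r>0\,.
\end{equation}
We also need the isoperimetric deficit $\iso(E):=P(E)/P(B_{r_E})-1$ and the weighted asymmetry
\[
\Gamma(E):=\inf_{x\in\R^n}\frac1{|E|}\int_{E\Delta B_{r_E}(x)}\min\Big\{n\,\Big|\frac{|y-x|}{r_E}-1\Big|,\,1\Big\}\,dy\,.
\]

\begin{defn}
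Let $\eta\in(0,1)$. A convex body $K$ is \emph{$\eta$-round} if every point of $\pa K$ lies on the boundary of a closed ball of radius $(1-\eta)r_K$ contained in $K$, and on the boundary of a closed ball of radius $(1+\eta)r_K$ containing $K$.
\end{defn}

The boundary of such a body is of class $C^{1,1}$, and its principal radii of curvature lie between $(1-\eta)r_K$ and $(1+\eta)r_K$.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $n\ge2$ and $r>0$, and let $E\subset\R^n$ be measurable with $0<|E|<\infty$. For every $\eta\in(0,1)$ there is an $\eta$-round convex body $K$ with $|K|=|E|$ and
\begin{equation}\label{main1}
\frac{|E\Delta K|}{|E|}\le\frac C\eta\,\de_r(E)\,.
\end{equation}
Moreover,
\begin{equation}\label{main2}
\alpha(E)^2\le16\,\Gamma(E)\le C\,\de_r(E)\,.
\end{equation}
\end{thm}

The main point is \eqref{main1}; the estimate \eqref{main2} is a step in its proof. No smallness of the deficit is assumed. Taking $\eta=1/2$ we find
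\begin{equation}\label{convex}
\inf\Big\{\frac{|E\Delta K|}{|E|}:\ K\mbox{ convex}\Big\}\le C\,\de_r(E)\,.
\end{equation}
At the other end of the scale, an $\eta$-round body has asymmetry at most $2n\eta$, so \eqref{main1} with $\eta=\sqrt{\de_r(E)}$ contains \eqref{fmm}. The limit $r\to0^+$ gives the following statement.

\begin{cor}\label{cor}
If $E$ has finite perimeter, then Theorem \ref{main} holds with $n\,\iso(E)$ in place of $\de_r(E)$.
\end{cor}

\begin{rem}
The powers of $\de_r(E)$ and $\eta$ are optimal for every $r$. In this remark constants depend on $n$, and $\eta$ is small. Let $E$ be the star-shaped set with radial function $1+\zeta$, where
\[
\zeta(\theta)=a\cos(k\theta_1),\qquad a=M\eta/k^2,\qquad k\ge M\gg1\,.
\]
Since $\zeta$ is $ak$-Lipschitz, the radial function of $I_r(E)$ is at most $1+r+\zeta+C\min\{r,1\}(ak)^2$. Hence $\de_r(E)\le C(ak)^2=CMa\eta$. If $K$ is $\eta$-round, $|K|=|E|$ and $|E\Delta K|\le a$, then its radial function $1+v$ satisfies $\|v\|_{C^{1,1}}\le C\eta$. Fix a bump function $\varphi\ge0$ on the sphere, supported in $\{|\theta_1|<1/2\}$. Two integrations by parts give $|\int v\varphi\cos(k\theta_1)|\le Ca/M$, whereas $\int\zeta\varphi\cos(k\theta_1)\ge ca$. For $M$ large and fixed we get $|E\Delta K|\ge ca\ge c\,\de_r(E)/\eta$, and $\de_r(E)\to0$ as $k\to\infty$. If $K$ is only convex, the Hessian of $v$ is a measure of bounded mass, and the same argument with $\eta=1$ shows that the exponent in \eqref{convex} is optimal.
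\end{rem}

\begin{rem}
One cannot take the convex hull of $E$ in \eqref{convex}. A unit ball together with a distant point has deficit $O(r^{n-1})$ as $r\to0^+$, while its convex hull is as large as we like.
\end{rem}

\subsection{Relations with other stability problems}
Inequality \eqref{conc} is the Brunn--Minkowski inequality with one summand a ball. The estimate \eqref{fmm}, which followed a quartic bound of Carlen and Maggi \cite{CM}, was extended to an arbitrary convex summand by Barchiesi and Julin \cite{BJ}, with a constant exponential in $n$. It was then extended to two arbitrary sets, for small deficits, by Figalli, van Hintum and Tiba \cite{FHT}.

The closest result to \eqref{convex} is the linear stability theorem of \cite{FHT}; see \cite{HST} for the case of equal sets. It states that if $|A|=|A'|$, $t\le1/2$, and $|tA+(1-t)A'|\le(1+\de)|A|$ with $\de<d_{n,t}$, then the convex hulls of $A$ and $A'$ exceed these sets by at most $t^{-cn^8}\de\,|A|$. In our setting $t=\min\{r,r_E\}/(r+r_E)$ and $\de=\frac t{1-t}\,\de_r(E)$. So, when one set is a ball and the hull is replaced by the nearest convex set, \eqref{convex} improves the factor $t^{-cn^8}$ to $C/t$ and removes the smallness assumption. This is the dependence on $t$ that survives in the isoperimetric limit. We know of no earlier estimate involving curvature as in \eqref{main1}.

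Corollary \ref{cor} may be compared with two results on perimeters. The selection principle of Cicalese and Leonardi \cite{CL} reduces the quantitative isoperimetric inequality to nearly spherical sets by compactness and regularity theory; here a nearly spherical set is constructed for each given $E$, with a sharp rate. For crystalline perimeters, Figalli and Zhang \cite{FZ} showed that the deficit bounds linearly the distance from the polytopes with faces parallel to those of the Wulff shape. Our result is a counterpart of this for the Euclidean perimeter.

We do not obtain \eqref{convex} with an absolute constant when the ball is replaced by a general convex body, or by a general set. Our proof relies on the spectral gap of the sphere.

\subsection{Description of the proof of Theorem \ref{main}}
Let $r_E=1$. We first prove \eqref{main2} for the perimeter, starting from an identity of Fusco and Julin \cite{FJ}. Near the unit sphere we use a dual form of the spectral argument of Fuglede \cite{Fu}. Away from it we compress the set radially and apply the isoperimetric inequality to the image. This splitting by amplitude, including the idea of subtracting a constant from the largest part, is adapted from the work of Dolbeault, Esteban, Figalli, Frank and Loss on the Sobolev inequality \cite{DEFFL}. The passage from small to large asymmetry by a continuous rearrangement is due to Christ \cite{Ch}.

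As in \cite{CM,FMM}, we then choose a neighborhood $I_\rho(E)$ with small isoperimetric deficit. We return to $E$ by applying \eqref{conc} to the union of $E$ with a ball, a device from \cite{BJ}. This shows that $E$ is close to a star-shaped set whose radial function $1+\zeta$ has small Dirichlet energy at scale $\rho$.

The key step is to alter $\zeta$ by a small amount in $L^1$ so that its increments are bounded by a small multiple of the squared distance. By Kantorovich duality, the only obstruction is a partial transport plan along which $\zeta$ increases by more than the quadratic cost. Along an optimal plan the interpolating measures have bounded density, so the increase is controlled by the Dirichlet energy. This use of the density bound goes back to Loeper \cite{Lo}. The resulting inequality says that each ball of a family of small inner balls is contained in each ball of a family of large outer balls. We place $K$ between the two families, by a geometric version of the regularization of Lasry and Lions \cite{LL}.

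\subsection{Organization of the paper}
Section \ref{sec iso} treats the perimeter. In Section \ref{sec star} we prove the bound on $\Gamma(E)$ and reduce to star-shaped sets, and in Section \ref{sec round} we construct $K$.

From now on $C$ and $c$ are positive absolute constants. We write $B=B_1$, $S=\pa B$ and $\hat x=x/|x|$, and we denote by $\sigma$ the uniform probability measure on $S$. We set $m=|\cdot|/|B|$, so that $dm=n\,t^{n-1}dt\,d\sigma$ in polar coordinates.

\section{A stability estimate for the perimeter}\label{sec iso}

\begin{thm}\label{thm iso}
If $G$ is a bounded set of finite perimeter with $|G|>0$, then $\Gamma(G)\le C\,n\,\iso(G)$.
\end{thm}

By scaling we assume $m(G)=1$, and we set $\e=n\,\iso(G)=P(G)/|B|-n$. Let $\ell\in(0,1/10)$ be a small absolute constant, to be fixed later, and put
\[
h=\frac\ell n\,,\qquad \chi(x)=\max\Big\{-1,\min\Big\{1,\frac{|x|-1}h\Big\}\Big\}\,,
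\]
\[
\g(G)=\int_{G\Delta B}|\chi|\,dm=\int(1_G-1_B)\,\chi\,dm\,,\qquad \g^*(G)=\inf_{x\in\R^n}\g(G-x)\,.
\]
Then $\Gamma(G)\le\g^*(G)\le2$, and $\g^*$ is continuous under $L^1$-convergence. Let $\nu$ be the outer unit normal of $G$. For an interval $J\subset(0,\infty)$ define
\[
O(J)=\frac1{|B|}\int_{\pa^*G\cap\{|x|\in J\}}(1-\nu\cdot\hat x)\,d\H^{n-1},\qquad
M(J)=m\big((G\Delta B)\cap\{|x|\in J\}\big).
\]
Since ${\rm div}\,\hat x=(n-1)/|x|$ and $|G|=|B|$, the divergence theorem gives
\begin{equation}\label{identity}
\e=O((0,\infty))-\int_{G\Delta B}V\,dm\,,\qquad V(x)=(n-1)\Big|1-\frac1{|x|}\Big|\,.
\end{equation}

In the next two lemmas $G$ is a smooth bounded open set. Almost every ray from the origin then meets $\pa G$ transversally. We call $x\in\pa G$ an \emph{entry point} if $\nu\cdot\hat x<0$. At such a point $1-\nu\cdot\hat x\ge2|\nu\cdot\hat x|$, so by the area formula
\begin{equation}\label{entry}
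\sigma\big(\{\theta:\ t\theta\mbox{ is an entry point for some }t\in J\}\big)\le\frac{O(J)}n
\end{equation}
whenever $J\subset(1-2h,1+2h)$.

\begin{lem}\label{lem far}
There is $\g_0=\g_0(\ell)>0$ such that, if $\g(G)\le\g_0$ and $j\in\{1,2\}$, then
\begin{align}
\int_{B_{1-jh}\setminus G}(V+1)\,dm&\le O((0,1-jh))+\frac C\ell\,M((1-(j+1)h,1-jh))\,,\label{in}\\
\int_{G\setminus B_{1+jh}}(V+1)\,dm&\le O((1+jh,\infty))+C\,M((1+jh,1+(j+1)h))\,.\label{out}
\end{align}
\end{lem}

\begin{proof}
The vector field $X=(1-\frac{n-2}n|x|)\,\hat x$ satisfies ${\rm div}\,X=V+1$ in $B$, and $-X\cdot\nu\le1-\nu\cdot\hat x$ on $\pa G\cap B$. For a.e. $t\in J=(1-(j+1)h,1-jh)$, the divergence theorem on $B_t\setminus G$ gives
\[
\int_{B_t\setminus G}(V+1)\,dm\le O((0,t))+3\,\sigma(\{\theta:t\theta\notin G\})\,,
\]
because $n-(n-2)t\le3$. The average over $t\in J$ of the last term is at most $CM(J)/\ell$. Since $V\le1$ on $\{|x|\in J\}$, this proves \eqref{in}.

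To prove \eqref{out}, let $t_0=1+jh$ and $\tau=2/(n-1)$. We use $f=t^{(n-1)/2}$ as radial variable, so that $t^{n-1}=f^2$ and $t^n=f^{2+\tau}$. Let $f_0$ be the value of $f$ at $t_0$, let $\tilde f=f-f_0$, and let $s(f)=\sigma(\{\theta:t\theta\in G\})$. Denote by $\tilde G$ the image of $G\setminus\ov{B_{t_0}}$ under the radial map $t\theta\mapsto\tilde f^{\,\tau}\theta$.

Write $\nu=\nu_1\hat x+\nu'$ with $\nu'\perp\hat x$, and set $\lambda=f/\tilde f\ge1$. The cofactor matrix of this map sends $\nu$ to $\lambda^{-2}(\nu_1\hat x+\lambda\nu')$. In particular $\tilde G$ has finite perimeter. By squaring one checks that
\[
\sqrt{\nu_1^2+\lambda^2|\nu'|^2}\le\nu_1+\lambda^2(1-\nu_1)\,.
\]
Hence the integral of $1-\nu\cdot\hat x$ does not increase under the map, and the divergence theorem on $\tilde G$ yields
\[
O((t_0,\infty))\ge\frac{P(\tilde G)}{|B|}-n\int_{f_0}^\infty s\,d(\tilde f^2)\,.
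\]
Now $m(\tilde G)=\int_{f_0}^\infty s\,d(\tilde f^{2+\tau})\le m(G\setminus B_{t_0})\le\g_0$. With $\Lambda=\log(1/\g_0)$, the isoperimetric inequality gives
\[
P(\tilde G)/|B|\ge n\,m(\tilde G)^{1-1/n}\ge(n+\Lambda)\,m(\tilde G)\,.
\]
The left-hand side of \eqref{out} equals $n\int_{f_0}^\infty s\,d(f^{2+\tau}-f^2)$. Therefore $O((t_0,\infty))$ exceeds it by at least $\int_{f_0}^\infty s\,D\,df$, where
\[
D=\Lambda(2+\tau)\tilde f^{1+\tau}-n\big[(2+\tau)(f^{1+\tau}-\tilde f^{1+\tau})-2f_0\big]\,.
\]
By convexity the bracket is at most $f_0\big((2+\tau)(1+\tau)f^\tau-2\big)\le7\tau f_0f^{1+\tau}$. As $n\tau\le4$ and $f_0\le2$,
\[
D\ge2\Lambda\,\tilde f^{1+\tau}-56\,f^{1+\tau}\,.
\]
For $t\ge t_0+h$ we have $\tilde f\ge c\,\ell f$, and so $D\ge0$ if $\g_0$ is small in terms of $\ell$. The range $t_0<t<t_0+h$ contributes at least $-28\,M((t_0,t_0+h))$.
\end{proof}

Let $\Pi_k$ be the projection of $L^2(\sigma)$ onto the spherical harmonics of degree less than $k$.

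\begin{lem}\label{lem layer}
Let $\ell$ be small enough, $k\ge2$ and $n\ge Ck^2$. If $J\subset(1-2h,1+2h)$ is an open interval and $g(\theta)=\int_J(1_G-1_B)(t\theta)\,t^{n-1}dt$, then
\[
O(J)\ge(1-C\ell)\,\frac{kn^2}2\,\|g\|_2^2-Ck^2n^2\,\|\Pi_kg\|_2^2\,.
\]
\end{lem}

\begin{proof}
Let $\bar g=\int g\,d\sigma$ and let $w$ solve $-\Delta w=kn\,(g-\bar g)$ on $S$. Then $w\in W^{2,p}(S)$ for all $p<\infty$. Since $S$ has Ricci curvature $n-2$, the reverse Poincar\'e inequality \cite[Theorem 4.7.2]{BGL} gives
\[
\|\nabla e^{t\Delta}F\|_\infty\le\Big(\frac{n-2}{e^{2(n-2)t}-1}\Big)^{1/2}\|F\|_\infty\,.
\]
Integrating in $t$ and using $|g|\le8h$, we get $\|\nabla w\|_\infty\le Ck\ell/\sqrt n$. Thus the tangential field $Y(x)=|x|\,\nabla w(\hat x)$ satisfies $|Y|^2\le\ell$ on $\{|x|\in J\}$, and ${\rm div}\,Y=\Delta w(\hat x)$.

Let $\Sigma=\pa G\cap\{|x|\in J\}$. As $|Y\cdot\nu|\le\frac12|Y|^2+1-\nu\cdot\hat x$, the divergence theorem gives
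\[
kn^2\|g-\bar g\|_2^2=-\frac1{|B|}\int_\Sigma Y\cdot\nu\le\frac1{2|B|}\int_\Sigma|Y|^2\,\nu\cdot\hat x+(1+\ell)\,O(J)\,.
\]
Along a ray the sign of $\nu\cdot\hat x$ alternates from one crossing to the next, and an alternating sum of increasing positive numbers is at most the largest of them. By the area formula,
\[
\frac1{|B|}\int_\Sigma|Y|^2\,\nu\cdot\hat x\le n(1+2h)^{n+1}\|\nabla w\|_2^2\le(1+C\ell)\,k^2n^3\sum_{j\ge1}\frac{\|g_j\|_2^2}{j(j+n-2)}\,,
\]
where $g_j$ is the component of $g$ of degree $j$. It remains to note that $j(j+n-2)$ is at least $kn$ for $j\ge k$, and at least $n/2$ for $j\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm iso}]
In the first three steps we find absolute constants $n_0$ and $\g_0<1$ such that
\begin{equation}\label{local}
\g^*(G)\le C\e\qquad\mbox{if $n\ge n_0$ and $\g^*(G)<\g_0$.}
\end{equation}
By approximation we may take $G$ smooth, bounded and open. The infimum defining $\g^*(G)$ is attained, and we translate $G$ so that it equals $\g:=\g(G)$. Put
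\[
J_0=(1-h,1+h),\qquad J_+=(1+h,1+2h),\qquad J_-=(1-2h,1-h),
\]
and let $g_0,g_\pm$ be the corresponding functions of Lemma \ref{lem layer}.

\medskip

\noindent{\it Step one: the central shell.} Minimality of the center gives $\int_G\nabla\chi\,dm=0$, that is, $\int g_0(\theta)\,\theta\,d\sigma=0$. Since $|G|=|B|$, we also have $n|\int g_0\,d\sigma|\le\g$. Lemma \ref{lem layer} with $k=2$ yields
\[
O(J_0)\ge(1-C\ell)\,n^2\|g_0\|_2^2-C\g^2\,.
\]
Let $\g_c$ be the part of the integral $\g$ coming from $\{|x|\in J_0\}$. On a ray with no entry point in this shell, $G$ occupies an interval $(1-h,1+s)$ of $J_0$, with $|s|\le h$. The integrand of $\g_c$ with respect to $\sigma$ is then at most $(1+C\ell)n^2g_0^2/(2\ell)$. On any other ray it is at most $2\ell$. By \eqref{entry},
\[
\ell\g_c\le(1+C\ell)\,\frac{n^2}2\,\|g_0\|_2^2+\frac{O(J_0)}n\,.
\]
We now fix $\ell$ so small that, for $n$ large, these two inequalities imply $O(J_0)\ge\frac74\ell\g_c-C\g^2$. Since $V\le\frac54\ell|\chi|$ on the shell, \eqref{identity} and Lemma \ref{lem far} with $j=1$ give
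\begin{equation}\label{almost}
\e\ge\frac\ell2\,\g_c+(\g-\g_c)-C\g^2-C\big(M(J_+)+M(J_-)\big)\,.
\end{equation}
Here and below, constants may depend on the fixed number $\ell$.

\medskip

\noindent{\it Step two: the adjacent shells.} By \eqref{identity} and Lemma \ref{lem far} with $j=2$,
\begin{equation}\label{crude}
O((1-2h,1+2h))\le\e+C\g\,.
\end{equation}
A spherical harmonic $Y_j$ of degree $j$ satisfies $\|Y_j\|_4\le3^{j/2}\|Y_j\|_2$ in every dimension \cite{Be}. By duality, $\|\Pi_kg\|_2\le C(k)\|g\|_{4/3}$. As $n|g_\pm|\le1$ and $n\|g_\pm\|_1=M(J_\pm)\le\g$, we get $n^2\|\Pi_kg_\pm\|_2^2\le C(k)\g^{3/2}$. Thus, for $n\ge Ck^2$, Lemma \ref{lem layer} and \eqref{crude} give
\[
n^2\|g_\pm\|_2^2\le\frac Ck\,(\e+\g)+C(k)\,\g^{3/2}\,.
\]
Suppose that $g_+(\theta)\ne0$. Then either $G$ contains the segment $\{t\theta:1<t<1+h\}$, or there is an entry point $t\theta$ with $1<t<1+2h$. Similarly, if $g_-(\theta)\ne0$, either $G$ misses the segment $\{t\theta:1-h<t<1\}$, or there is an entry point with $1-2h<t<1$. The first alternative holds on a set of directions of measure at most $C\g$. By \eqref{entry} and \eqref{crude}, $\sigma(\{g_\pm\ne0\})\le C(\e+\g)$. The Cauchy--Schwarz inequality now gives
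\[
M(J_\pm)=n\|g_\pm\|_1\le\Big(\frac C{\sqrt k}+C(k)\,\g_0^{1/4}\Big)(\e+\g)\,.
\]

\medskip

\noindent{\it Step three: conclusion of the local estimate.} Insert this bound in \eqref{almost}. Choosing first $k$ large, and then $\g_0$ small and $n_0$ large, we obtain \eqref{local}.

\medskip

\noindent{\it Step four: large asymmetry.} Let $n\ge n_0$ and $\g^*(G)\ge\g_0$. Polarization with respect to a half-space preserves volume and boundedness and does not increase perimeter, and a suitable sequence of iterated polarizations of $G$ converges to $B$ in $L^1$; see \cite{BS,VS}. Each polarization of a bounded set is joined to the set itself by an $L^1$-continuous path of polarizations: it suffices to translate the half-space until it contains the set. By continuity of $\g^*$ there is a bounded set $G'$ with $m(G')=1$, $P(G')\le P(G)$ and $\g^*(G')=\g_0/2$. By \eqref{local} we get $\e\ge c\ge c\,\Gamma(G)/2$.

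\medskip

\noindent{\it Step five: small dimensions.} By the theorem of Fusco and Julin \cite{FJ}, after a translation $O((0,\infty))\le C(n)\,\e$. Since $\e\ge0$ and $V\ge\frac14\min\{n||x|-1|,1\}$, identity \eqref{identity} gives $\Gamma(G)\le4C(n)\,\e$. This covers the finitely many dimensions $n<n_0$.
\end{proof}

\section{Reduction to star-shaped sets}\label{sec star}

Given $\zeta:S\to[-1/n,1/n]$, let $E_\zeta=\{t\theta:\theta\in S,\ 0\le t<1+\zeta(\theta)\}$.

\begin{prop}\label{prop star}
There is an absolute constant $\de_0>0$ with the following property. Let $E$ be a Borel set with $m(E)=1$ and $\de:=\de_r(E)\le\de_0$. Then $\Gamma(E)\le C\de$. Moreover, after translating $E$, there are $\rho\in(0,1]$ and Borel functions $\zeta,\zeta_\rho:S\to[-1/n,1/n]$ with $\zeta\le\zeta_\rho$, such that
\begin{gather}
\zeta(\theta')\le\zeta_\rho(\theta)+\frac4\rho\,|\theta-\theta'|^2\qquad\mbox{if }|\theta-\theta'|\le\frac\rho2\,,\label{pair}\\
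\int_S(\zeta_\rho-\zeta)\,d\sigma\le C\,\frac{\rho\,\de}n\,,\label{energy}\\
m(E\Delta E_\zeta)\le C\de\,.\label{star}
\end{gather}
\end{prop}

\begin{proof}
{\it Step one: choice of $\rho$.} The set $E$ is bounded, because $|I_r(E)|<\infty$. Let $d(s)=r_{I_s(E)}-1-s$, which is non-negative by \eqref{conc}. By the coarea formula, $d$ is locally absolutely continuous on $(0,\infty)$ and $d'(s)=\iso(I_s(E))\ge0$ for a.e. $s$. Bernoulli's inequality gives $\de\ge\max\{r,1/r\}\,n\,d(r)/(1+r)$. So, with $r_1=\min\{r,1\}$, we have $d(r_1)\le d(r)\le2r_1\de/n$. Hence there is $\rho\in[r_1/2,r_1]$ such that $G=I_\rho(E)$ has finite perimeter and
\begin{equation}\label{rho}
n\,\iso(G)\le4\de\,,\qquad R:=r_G=1+\rho+d\,,\qquad 0\le n\,d\le4\rho\de\,,
\end{equation}
where $d=d(\rho)$. By Theorem \ref{thm iso}, $\Gamma(G)\le C\de$. The infimum defining $\Gamma(G)$ is attained if $\de_0$ is small, and we put the origin at an optimal center.

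\medskip

\noindent{\it Step two: the bound on $\Gamma(E)$.} For $F=E$ or $F=G$, set
\[
\mu_F(t)=\frac{|F\setminus B_{r_F+t}|}{|F|}\quad\mbox{if }t\ge0\,,\qquad
\mu_F(t)=\frac{|B_{r_F+t}\setminus F|}{|F|}\quad\mbox{if }t<0\,.
\]
By the layer-cake formula, the quantity minimized in the definition of $\Gamma(F)$ takes at $x=0$ the value
\begin{equation}\label{cake}
\frac n{r_F}\int_{-r_F/n}^{r_F/n}\mu_F(t)\,dt\,.
\end{equation}
Let $|t|\le1/n$. We have $I_\rho(E\cup B_{1+t})\subset G\cup B_{R+t}$, and the latter set has measure $m$ equal to $(R+t_+)^n+\mu_G(t)R^n$. Since $1\le R\le3$, \eqref{conc} gives
\[
r_{E\cup B_{1+t}}\le1+t_++d+\frac4n\,\mu_G(t)\,.
\]
On the other hand $\mu_E(t)=r_{E\cup B_{1+t}}^n-(1+t_+)^n$. Therefore $\mu_E(t)\le C(nd+\mu_G(t))$, and
\begin{equation}\label{gammaE}
\Gamma_0:=n\int_{-1/n}^{1/n}\mu_E(t)\,dt\le C\de\,.
\end{equation}
In particular $\Gamma(E)\le C\de$. By monotonicity, $\mu_\pm:=\mu_E(\pm1/n)\le C\de$.

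\medskip

\noindent{\it Step three: the radial functions.} Let $I=(-1/n,1/n)$ and define
\[
A(\theta)=\{t\in I:(1+t)\theta\in E\}\,,\qquad A_\rho(\theta)=\{t\in I:(1+\rho+t)\theta\in G\}\,,
\]
\[
\zeta(\theta)=|A(\theta)|-\frac1n\,,\qquad\zeta_\rho(\theta)=|A_\rho(\theta)|-\frac1n\,.
\]
The set $A_\rho(\theta)$ contains
\[
A'(\theta)=\{t\in I:(t,t+2\rho)\cap A(\theta)\ne\emptyset\}\,,
\]
and $A'(\theta)$ contains all but finitely many points of $A(\theta)$. Thus $\zeta\le\zeta_\rho$.

Next let $0<|\theta-\theta'|\le\rho/2$ and $k=4|\theta-\theta'|^2/\rho\le\rho$. For $t\in A(\theta')$, the squared distance between $(1+t)\theta'$ and $(1+\rho+t-k)\theta$ is
\[
(\rho-k)^2+(1+t)(1+\rho+t-k)|\theta-\theta'|^2<\rho^2-\rho k+4|\theta-\theta'|^2=\rho^2\,.
\]
Hence $(A(\theta')-k)\cap I\subset A_\rho(\theta)$, which proves \eqref{pair}.

\medskip

\noindent{\it Step four: proof of \eqref{energy}.} Let $R_+$ and $R_-$ be the radii of balls with the volumes of $E\cup B_{1+1/n}$ and $E\cap B_{1-1/n}$. For $\de_0$ small, $R_+\le1+C/n$ and $1/R_-\le1+C/n$. Applying \eqref{conc} to these two sets, we get
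\begin{align*}
m(G\setminus B_{1+\rho+1/n})&\ge\int_{1+1/n}^{R_+}\Big(1+\frac\rho s\Big)^{n-1}d(s^n)\ge(1+\rho)^{n-1}(1-C\rho)\,\mu_+\,,\\
m(B_{1+\rho-1/n}\setminus G)&\le\int_{R_-}^{1-1/n}\Big(1+\frac\rho s\Big)^{n-1}d(s^n)\le(1+\rho)^{n-1}(1+C\rho)\,\mu_-\,.
\end{align*}
For $t\in I$ let $p(t)=\sigma(\{\theta:t\in A(\theta)\})$ and $p_\rho(t)=\sigma(\{\theta:t\in A_\rho(\theta)\})$, so that $p\le p_\rho$ a.e. Let also
\[
w(t)=(1+t)^{n-1}\,,\qquad w_\rho(t)=\Big(1+\frac t{1+\rho}\Big)^{n-1}\,.
\]
We compute $m(G)-m(B_{1+\rho})$ and $m(E)-m(B)$ in polar coordinates. Using \eqref{rho} and the two bounds above, we find
\begin{align*}
C\rho\de\ge\frac{R^n-(1+\rho)^n}{(1+\rho)^{n-1}}&\ge n\int_I(p_\rho-1_{\{t<0\}})\,w_\rho\,dt+\mu_+-\mu_--C\rho(\mu_++\mu_-)\,,\\
0&=n\int_I(p-1_{\{t<0\}})\,w\,dt+\mu_+-\mu_-\,.
\end{align*}
On $I$ we have $w,w_\rho\ge1/e$ and $|w_\rho-w|\le C\rho\,n|t|\,w$. Also,
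\[
n\int_I|p-1_{\{t<0\}}|\,n|t|\,w\,dt\le\Gamma_0\,.
\]
Subtracting the second relation from the first and using \eqref{gammaE}, we obtain $n\int_I(p_\rho-p)\,dt\le C\rho\de$. By Fubini's theorem this is \eqref{energy}.

\medskip

\noindent{\it Step five: proof of \eqref{star}.} Fix $\theta$ and omit it from the notation. Let $u=|(-1/n,\zeta)\setminus A|\le1$, so that $|A\Delta(-1/n,\zeta)|=2u$. We claim that
\[
\zeta_\rho-\zeta\ge|A'\setminus A|\ge\min\{u,2\rho\}\ge\rho\,u\,.
\]
Only the middle inequality needs proof, and we may assume $A\ne\emptyset$. If $A'$ contains $(-1/n,\sup A)$, then $|A'\setminus A|\ge u$, because $\zeta\le\sup A$. Otherwise there is $t_1\in(-1/n,\sup A)$ with $t_1\notin A'$. Then $t_2=\inf(A\cap(t_1,\infty))\ge t_1+2\rho$, and $(t_2-2\rho,t_2)\subset A'\setminus A$. This proves the claim.

By \eqref{energy} we deduce $\int u\,d\sigma\le C\de/n$. Hence
\[
m(E\Delta E_\zeta)\le\mu_++\mu_-+2e\,n\int_Su\,d\sigma\le C\de\,.\qedhere
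\]
\end{proof}

\section{Approximation by round bodies}\label{sec round}

Let $d_S\le\pi$ be the geodesic distance on $S$. We use two results from optimal transport.

The first is Kantorovich duality in the form given by Kellerer \cite{Ke}. If $F$ is a bounded Borel function on $S\times S$, then the supremum of $\int F\,d\omega$ over the couplings $\omega$ of $\sigma$ with itself equals the infimum of $\int(a+b)\,d\sigma$ over the integrable Borel functions $a,b:S\to(-\infty,\infty]$ such that $F(x,y)\le a(x)+b(y)$ for all $x,y$.

The second is the density bound for displacement interpolation under non-negative Ricci curvature; see \cite{CMS} and \cite[Corollary 19.5]{Vi}. Let $\omega$ be an optimal plan for the cost $d_S^2$ between two measures of equal mass, both at most $\sigma$. For $\omega$-a.e. $(x,y)$ there is a unique minimizing geodesic $(x_s)_{s\in[0,1]}$ from $x$ to $y$, and for each $s$ the image of $\omega$ under $(x,y)\mapsto x_s$ is at most $\sigma$.

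\begin{lem}\label{lem dual}
Let $\zeta$ be as in Proposition \ref{prop star}, with $\de>0$, and let $\kappa\in(0,1]$. There are Borel functions $\zeta^\pm:S\to[-1/n,1/n]$ with $\zeta^-\le\zeta\le\zeta^+$, such that
\begin{equation}\label{sandwich}
\zeta^-(y)\le\zeta^+(x)+\kappa\,d_S(x,y)^2\qquad\forall\,x,y\in S\,,
\end{equation}
and $\int_S(\zeta^+-\zeta^-)\,d\sigma\le C\de/(n\kappa)$.
\end{lem}

\begin{proof}
Let $F(x,y)=\zeta(y)-\zeta(x)-\kappa\,d_S(x,y)^2$. We claim that
\begin{equation}\label{partial}
\int F\,d\omega\le\frac{C\de}{n\kappa}
\end{equation}
for every non-negative measure $\omega$ on $S\times S$ whose marginals are at most $\sigma$. Replacing $\omega$ by an optimal plan with the same marginals does not decrease the integral, so we may assume that $\omega$ is optimal.

Let $N=\lceil7/(\rho\kappa)\rceil\le8/(\rho\kappa)$, and divide the geodesic from $x$ to $y$ into $N$ equal arcs. Each has length at most $\pi/N\le\rho/2$. Summing \eqref{pair} over these arcs,
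\[
\zeta(y)-\zeta(x)\le\sum_{j=0}^{N-1}(\zeta_\rho-\zeta)(x_{j/N})+\frac4{N\rho}\,d_S(x,y)^2\,.
\]
Since $4/(N\rho)\le\kappa$, the function $F(x,y)$ is bounded by the sum on the right. Each term of that sum is non-negative, and each $x_{j/N}$ has law at most $\sigma$. Hence $\int F\,d\omega\le N\int(\zeta_\rho-\zeta)\,d\sigma$, and \eqref{partial} follows from \eqref{energy}.

Restricting a coupling to $\{F>0\}$, we see from \eqref{partial} that the integral of $F_+$ against any coupling of $\sigma$ with itself is at most $C\de/(n\kappa)$. By duality there are $a,b$ with
\[
F_+(x,y)\le a(x)+b(y)\quad\forall\,x,y\,,\qquad\int(a+b)\,d\sigma\le\frac{2C\de}{n\kappa}\,.
\]
As $\inf a+\inf b\ge0$, after moving a constant from one function to the other we have $a,b\ge0$. We take $\zeta^+=\min\{\zeta+a,1/n\}$ and $\zeta^-=\max\{\zeta-b,-1/n\}$.
\end{proof}

\begin{lem}\label{lem balls}
Let $\beta\in(0,1/8)$, and let $\zeta^\pm:S\to[-1/n,1/n]$ satisfy \eqref{sandwich} with $\kappa=\beta/100$. Then there is an $8\beta$-round convex body $K$, containing the origin in its interior, whose radial function lies between $1+\zeta^-$ and $1+\zeta^+$.
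\end{lem}

\begin{proof}
Define
\[
\varphi(y)=\inf_{x\in S}\big\{\zeta^+(x)+\kappa\,d_S(x,y)^2\big\}\,,\qquad
\psi(x)=\sup_{y\in S}\big\{\varphi(y)-\kappa\,d_S(x,y)^2\big\}\,.
\]
Then $\zeta^-\le\varphi\le\psi\le\zeta^+$ and $\varphi(y)\le\psi(x)+\kappa\,d_S(x,y)^2$. If $\varphi_0=\inf\varphi$, both functions take values in $[\varphi_0,\varphi_0+\pi^2\kappa]\subset[\varphi_0,\varphi_0+\beta/10]$. Set
\[
R_0=1+\varphi_0\ge\tfrac12\,,\qquad p(y)=\beta+\varphi(y)-\varphi_0\,,\qquad q(x)=\beta-\psi(x)+\varphi_0\,.
\]
Fix $x,y\in S$ and write $d=d_S(x,y)$. We have $0<p(y)+q(x)\le2\beta+\kappa d^2$, $p(y)q(x)\ge\frac9{10}\beta^2$ and $|x-y|\ge2d/\pi$. Therefore
\begin{align*}
|p(y)y+q(x)x|^2&=(p(y)+q(x))^2-p(y)q(x)|x-y|^2\\
&\le4\beta^2+\tfrac1{20}\beta^2d^2-\tfrac13\beta^2d^2\le4\beta^2\,.
\end{align*}
It follows that the compact convex set
\[
Z=\bigcap_{x\in S}\ov{B_{2\beta}(-q(x)x)}
\]
contains all the points $p(y)y$. We let $K=Z+\ov{B_{R_0-\beta}}$. Then, for every $x\in S$,
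\[
\ov{B_{R_0-\beta}(p(x)x)}\subset K\subset\ov{B_{R_0+\beta}(-q(x)x)}\,.
\]
The ball on the left contains the origin in its interior. So the radial function of $K$ at $x$ lies between $R_0-\beta+p(x)=1+\varphi(x)$ and $R_0+\beta-q(x)=1+\psi(x)$.

It remains to check roundness. A point of $\pa K$ has the form $z+(R_0-\beta)\nu$, where $|\nu|=1$ and $z$ maximizes the scalar product with $\nu$ over $Z$. This point lies on the boundary of $\ov{B_{R_0-\beta}(z)}\subset K$. Let now $z'\in Z$, $s\in(0,1)$ and $z_s=(1-s)z+sz'$. If a closed ball with center $x_0$ and radius $2\beta$ contains $z$ and $z'$, then
\[
|z_s-x_0|^2\le4\beta^2-s(1-s)|z-z'|^2\,.
\]
Hence $Z$ contains the closed ball with center $z_s$ and radius $s(1-s)|z-z'|^2/(4\beta)$. By the choice of $z$, dividing by $s$ and letting $s\to0^+$,
\[
\nu\cdot(z'-z)+\frac{|z-z'|^2}{4\beta}\le0\,,
\]
which means that $z'\in\ov{B_{2\beta}(z-2\beta\nu)}$. Thus $K\subset\ov{B_{R_0+\beta}(z-2\beta\nu)}$, and the boundary of this ball passes through $z+(R_0-\beta)\nu$.

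Finally, $R_0-\beta\le r_K\le R_0+\beta$ and $(R_0+\beta)/(R_0-\beta)\le1+8\beta$. So the inner radius is at least $(1-8\beta)r_K$, and the outer radius is at most $(1+8\beta)r_K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By scaling we assume $m(E)=1$. Passing to a Borel subset of full measure does not increase $\de:=\de_r(E)$, so we may also assume that $E$ is Borel.

We first show that $\alpha(E)^2\le16\,\Gam{}(E)$. Whatever the choice of origin, $\mu_E(0)\in[\alpha(E)/2,1]$ and $\mu_E(t)\ge\mu_E(0)-2nt$ for $0\le t\le1/n$. Hence \eqref{cake} is at least $\mu_E(0)^2/4\ge\alpha(E)^2/16$.

If $\de>\de_0$, the remaining assertions hold with $K$ a ball, since $\Gamma(E)\le2$ and $m(E\Delta K)\le2$. If $\de\le\de_0$, then \eqref{main2} follows from Proposition \ref{prop star}. In particular, when $\de=0$ the set $E$ is equivalent to a ball and there is nothing more to prove.

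Let then $0<\de\le\de_0$. We apply Lemmas \ref{lem dual} and \ref{lem balls} with $\beta=\eta/8$ and $\kappa=\beta/100$, and obtain an $\eta$-round body $K'$. The radial functions of $K'$ and $E_\zeta$ both lie between $1+\zeta^-$ and $1+\zeta^+\le1+1/n$. By \eqref{star},
\[
m(E\Delta K')\le m(E\Delta E_\zeta)+e\,n\int_S(\zeta^+-\zeta^-)\,d\sigma\le\frac C\eta\,\de\,.
\]
The body $K=K'/r_{K'}$ is $\eta$-round and has the volume of $E$. One of $K$ and $K'$ contains the other, so
\[
m(K\Delta K')=|m(K')-m(E)|\le m(E\Delta K')\,.
\]
This proves \eqref{main1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We may assume $\iso(E)>0$. Choose smooth bounded open sets $E_j$ with $|E_j|=|E|$, $|E_j\Delta E|\to0$ and $P(E_j)\to P(E)$. For each $j$ we have $\de_r(E_j)\to n\,\iso(E_j)$ as $r\to0^+$. Hence there are $j$ and $r$ such that
\[
\de_r(E_j)\le2n\,\iso(E)\,,\qquad|E_j\Delta E|\le n\,\iso(E)\,|E|\,.
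\]
It suffices to apply Theorem \ref{main} to $E_j$, and to note that $|\Gamma(E)-\Gamma(E_j)|\le|E_j\Delta E|/|E|$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGL} D. Bakry, I. Gentil, M. Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem{BJ} M. Barchiesi, V. Julin, Robustness of the Gaussian concentration inequality and the Brunn--Minkowski inequality, \emph{Calc. Var. Partial Differential Equations} 56 (2017); arXiv:1608.07990.

\bibitem{Be} W. Beckner, Sobolev inequalities, the Poisson semigroup, and analysis on the sphere $S^n$, \emph{Proc. Natl. Acad. Sci. USA} 89 (1992), 4816--4819.

\bibitem{BS} F. Brock, A. Yu. Solynin, An approach to symmetrization via polarization, \emph{Trans. Amer. Math. Soc.} 352 (2000), 1759--1796.

\bibitem{CM} E. A. Carlen, F. Maggi, Stability for the Brunn--Minkowski and Riesz rearrangement inequalities, with applications to Gaussian concentration and finite range non-local isoperimetry, \emph{Canad. J. Math.} 69 (2017); arXiv:1507.03454.

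\bibitem{Ch} M. Christ, A sharpened Riesz--Sobolev inequality, arXiv:1706.02007.

\bibitem{CL} M. Cicalese, G. P. Leonardi, A selection principle for the sharp quantitative isoperimetric inequality, \emph{Arch. Ration. Mech. Anal.} 206 (2012), 617--643.

\bibitem{CMS} D. Cordero-Erausquin, R. J. McCann, M. Schmuckenschl\"ager, A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb, \emph{Invent. Math.} 146 (2001), 219--257.

\bibitem{DEFFL} J. Dolbeault, M. J. Esteban, A. Figalli, R. L. Frank, M. Loss, Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence, \emph{Camb. J. Math.} (2025); arXiv:2209.08651.

\bibitem{FHT} A. Figalli, P. van Hintum, M. Tiba, Sharp quantitative stability of the Brunn--Minkowski inequality, arXiv:2310.20643.

\bibitem{FMM} A. Figalli, F. Maggi, C. Mooney, The sharp quantitative Euclidean concentration inequality, arXiv:1601.04100.

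\bibitem{FZ} A. Figalli, Y. R.-Y. Zhang, Strong stability for the Wulff inequality with a crystalline norm, \emph{Comm. Pure Appl. Math.} 75 (2022), 422--446.

\bibitem{Fu} B. Fuglede, Stability in the isoperimetric problem for convex or nearly spherical domains in $\R^n$, \emph{Trans. Amer. Math. Soc.} 314 (1989), 619--638.

\bibitem{FJ} N. Fusco, V. Julin, A strong form of the quantitative isoperimetric inequality, \emph{Calc. Var. Partial Differential Equations} 50 (2014), 925--937.

\bibitem{FMP08} N. Fusco, F. Maggi, A. Pratelli, The sharp quantitative isoperimetric inequality, \emph{Ann. of Math.} 168 (2008), 941--980.

\bibitem{HST} P. van Hintum, H. Spink, M. Tiba, Sharp stability of Brunn--Minkowski for homothetic regions, \emph{J. Eur. Math. Soc.} 24 (2022), 4207--4223.

\bibitem{Ke} H. G. Kellerer, Duality theorems for marginal problems, \emph{Z. Wahrsch. Verw. Gebiete} 67 (1984), 399--432.

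\bibitem{LL} J.-M. Lasry, P.-L. Lions, A remark on regularization in Hilbert spaces, \emph{Israel J. Math.} 55 (1986), 257--266.

\bibitem{Lo} G. Loeper, Uniqueness of the solution to the Vlasov--Poisson system with bounded density, \emph{J. Math. Pures Appl.} 86 (2006), 68--79.

\bibitem{VS} J. Van Schaftingen, Explicit approximation of the symmetric rearrangement by polarizations, \emph{Arch. Math.} 93 (2009), 181--190.

\bibitem{Vi} C. Villani, \emph{Optimal Transport: Old and New}, Springer, 2009.

\end{thebibliography}

\end{document}
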